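\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
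\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{A superpolynomial bound in the toral rank conjecture,\\ with application to cohomologically symplectic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the rational cohomology of a finite CW-complex with an almost free action of an $r$-dimensional torus has dimension at least $(1+o(1))e^{2\sqrt r}/(2r)$. The general bounds known before are linear in $r$. If the formal dimension of the space is $O(r)$, we obtain an exponential bound. As an application, the toral rank conjecture holds for c-symplectic spaces of formal dimension $\leq 18$.
\end{abstract}

\section{Introduction}

A torus cannot act freely on a space that has too little cohomology. The expected quantitative form of this principle is Halperin's toral rank conjecture (TRC) from \cite{Ha}. It concerns continuous actions of $T^r=(S^1)^r$ which are almost free, that is, have finite isotropy groups.

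\begin{conj}
If $T^r$ acts almost freely on a finite CW-complex $X$, then $\dim H^*(X;\Q)\geq 2^r$.
\end{conj}

The conjecture has been verified for many classes of actions. For instance, Amann and Zoller \cite{AZ} deduce it for actions with formal Borel construction from Walker's theorem on total Betti numbers \cite{Wa}. Its analogue for $(\Z/2)^r$ was recently proved by VandeBogert \cite{Va}, as a consequence of a rank inequality for free complexes in characteristic $2$. In characteristic $0$ that inequality is false, by the examples of Iyengar and Walker \cite{IW}.

Much less is known about arbitrary torus actions. Allday and Puppe \cite{AP86} showed that $\dim H^*(X;\Q)\geq 2(r+1)$ for $r\geq 3$, and Amann \cite{Am} proved
\[\dim H^*(X;\Q)\geq 2(r+\lfloor r/3\rfloor).\]
We know of no earlier general bound that grows faster than linearly. Zoller brought Boij--S\"oderberg theory to the problem and obtained estimates that involve the formal dimension $n=\fd(X)$, the top degree of nonzero cohomology. If $b$ is the first Betti number and $k$ is the least odd degree with $H^k(X;\Q)\neq0$, his bounds \cite[Theorem 1.6]{Zo} read
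\begin{equation}\label{zoller}
\dim H^*(X)\geq\min_{0\leq j\leq b}\Big(2j\,\frac{n+r-1}{n-r+1}+2^{b-j}\Big),\qquad
\dim H^*(X)\geq 2\,\frac{n+r-1}{n-r+1}\dim H^{<k}(X).
\end{equation}

Our main result is a bound that requires no information on $X$ and grows faster than any polynomial. Let $C_r$ be the Chebyshev polynomial with $C_r(\cos\vartheta)=\cos r\vartheta$, and put
\[\Theta(r)=\frac{C_r(1+2/r)-1}{r}=\frac2r\sinh^2\Big(r\arsinh\frac1{\sqrt r}\Big)=(1+o(1))\,\frac{e^{2\sqrt r}}{2r}.\]

\begin{thm}\label{A}
If $T^r$ acts almost freely on a finite CW-complex $X$, then $\dim H^*(X;\Q)\geq\Theta(r)$.
\end{thm}

Thus $r$ is at most $(\frac14+o(1))(\log\dim H^*(X))^2$, whereas the TRC predicts a bound linear in the logarithm. The TRC itself remains open. Theorem \ref{A} is derived from a statement on free complexes over any field (Theorem \ref{alg}), which applies to $(\Z/p)^r$ as well.

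When the formal dimension is taken into account, the bound becomes exponential. For integers $0\leq r\leq L$ define
\[\lambda(r,L)=\min\Big\{\sum_{w=0}^L|a_w|\ :\ a_w\in\mathbb R,\ a_0=1,\ (1-t)^r\text{ divides }\sum_{w=0}^La_wt^w\Big\}.\]
Clearly $\lambda(r,r)=2^r$, and we will see that $\lambda(r,L)\geq\exp\big(r^2/(2L+1)\big)$.

\begin{thm}\label{B}
Let $T^r$ act almost freely on a finite CW-complex $X$, and let $n$, $b$, $k$ be as above.
\begin{enumerate}[(i)]
\item If $n>r$ and $L=\lfloor(n+r-1)/2\rfloor$, then
\[\dim H^*(X)\geq\min_{0\leq z\leq\min(b,r)}2^z\big(1+(b-z)\,\lambda(r-z,L-z)\big).\]
\item We have $n\geq r+k-1$ and
\[\dim H^*(X)\geq\lambda\Big(r,\Big\lfloor\frac{n+r-k+1}{2}\Big\rfloor\Big)\dim H^{<k}(X)\geq e^{r^2/(n+r+1)}\dim H^{<k}(X).\]
The constant in the first inequality is optimal for all $r$, all odd $k\geq3$ and all $n\geq r+k-1$.
\end{enumerate}
\end{thm}

A space of formal dimension $2m$ is \emph{c-symplectic} if its rational cohomology is a Poincar\'e duality algebra containing a class $\omega$ of degree $2$ with $\omega^m\neq0$. The TRC is known for such spaces under a Lefschetz condition \cite{LO} and in formal dimension $\leq8$ \cite{Zo}. Theorem \ref{B} extends the latter range.

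\begin{thm}\label{C}
The TRC holds for c-symplectic finite CW-complexes of formal dimension $\leq18$.
\end{thm}

Both Theorem \ref{A} and Theorem \ref{B} are proved by pairing the minimal Hirsch--Brown model with a supernatural vector bundle. This pairing is due to Eisenbud and Schreyer \cite{ES} and was extended to complexes by Eisenbud and Erman \cite{EE}. See \cite{Ba} for Boij--S\"oderberg theory of differential modules and \cite{Er} for applications to Betti numbers of modules of small regularity. To remove the dependence on $n$, we discard the grading and work on a blow-up determined by the action. There, the annihilator of the unit class defines a divisor $D$. The multiplicative structure forces all cohomology to die after a twist by $rD$, by an argument familiar from the Brian\c con--Skoda theorem \cite{LT}. The ratio $r$ between these two twists takes over the role of $n$. Error terms are made negligible by iterating Frobenius, in the spirit of the lim Ulrich sequences of \cite{IMW}.

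Section 2 sets up the algebraic models of an action, and Section 3 collects what we need from Boij--S\"oderberg theory. Theorems \ref{A} and \ref{B} are proved in Sections 4 and 5, each of which ends with a comparison to the known bounds. Section 6 treats c-symplectic spaces. Spaces are path connected, their cohomology is rational, and $r\geq1$ unless stated otherwise. The length of a module is denoted by $\ell$.

\section{Equivariant cohomology and unital complexes}

Let $T=T^r$ act almost freely on a finite CW-complex $X$. Then the Borel construction $X_T$ has finite dimensional cohomology (see \cite[Theorem 2.1]{Zo}). Let $B$ be its Sullivan minimal model, and let the cocycles $\xi_1,\ldots,\xi_r\in B^2$ represent the Chern classes of the principal bundle $ET\times X\to X_T$. The commutative differential graded algebra (cdga)
\[K=B\otimes\Lambda(y_1,\ldots,y_r),\qquad \deg y_i=1,\quad dy_i=\xi_i,\]
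has cohomology algebra $H^*(X)$. By a \emph{model of rank $r\geq0$} we mean any cdga $K$ of this form with $B^0=\Q$ and $\dim H^*(B)<\infty$. We call it \emph{reduced} if the classes $[\xi_i]\in H^2(B)$ are linearly independent.

Suppose the $[\xi_i]$ span a space of dimension $r-z$. After a linear change of the $y_i$, and after subtracting elements of $B^1$ from them, we have $\xi_1=\ldots=\xi_z=0$. Hence
\begin{equation}\label{split}
K\cong\Lambda(y_1,\ldots,y_z)\otimes K'
\end{equation}
with $K'$ reduced of rank $r-z$.

\begin{lem}\label{fd}
A model $K$ of rank $r$ has formal dimension $n=\fd(B)+r$. The subcomplex $B\otimes\Lambda^{<r}(y_1,\ldots,y_r)$ has no cohomology in degrees $\geq n$.
\end{lem}

\begin{proof}
Filtering by word length in the $y_i$ shows that the subcomplex has no cohomology above degree $\fd(B)+r-1$. The quotient by it is $B$, shifted by $r$.
\end{proof}

Let $R=\Q[x_1,\ldots,x_r]$ with $\deg x_i=2$, and give $A=R\otimes K$ the $R$-linear differential with $Dy_i=\xi_i-x_i$ that extends the one of $B$. Then $A=B\otimes\Lambda(y_i,Dy_i)$, so $H^*(A)=H^*(B)$ and $[x_i]=[\xi_i]$. The perturbation lemma gives an $R$-linear homotopy equivalence between $A$ and the \emph{minimal Hirsch--Brown model}
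\[(R\otimes H^*(K),\delta),\qquad \operatorname{im}\delta\subset(x_1,\ldots,x_r)\otimes H^*(K);\]
see \cite[Section 3.1]{Zo} or \cite[Appendix B]{AP93}. For degree reasons, $\delta$ maps $H^j(K)$ into the sum of the $R\otimes H^i(K)$ with $j-i$ positive and odd. In particular, $\delta(H^1(K))$ consists of linear relations among the $[\xi_i]$, and it vanishes if $K$ is reduced.

We will need only a small part of the multiplicative structure of $A$.

\begin{defn}
A $\Z/2$-graded complex $F$ over a commutative ring $S$ is \emph{unital} if there are an even cycle $u$ and a chain map $\mu\colon F\otimes_SF\to F$ such that $\mu(u\otimes-)$ is homotopic to the identity.
\end{defn}

\begin{lem}\label{unital}
Unitality is preserved by base change and by homotopy equivalences. If $F$ is unital, then $[u]$ and $H(F)$ have the same annihilator in $S$.
\end{lem}

\begin{proof}
The claim on base change is clear. Note that $\mu(dw\otimes-)$ is null-homotopic for every $w$. So if $su$ is a boundary, multiplication by $s$ is null-homotopic. For the same reason, if $f\colon F'\to F$ and $g\colon F\to F'$ are homotopy inverse, then $g(u)$ and $g\mu(f\otimes f)$ make $F'$ unital.
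\end{proof}

In particular, the minimal Hirsch--Brown model is unital.

\section{Boij--S\"oderberg theory}

\subsection{Supernatural bundles}

For integers $\zeta_i$, the following is the construction of \cite[Theorem 6.1]{ES}.

\begin{lem}\label{super}
Let $\kk$ be a field and $\zeta_1,\ldots,\zeta_{r-1}\in\Q$. There are a vector bundle $\cE$ on $\PP^{r-1}_\kk$ and a constant $\gamma>0$ such that, for all $j\in\Z$, the cohomology of $\cE(j)$ is concentrated in degree $\#\{i: j+\zeta_i<0\}$ and has dimension $\gamma\prod_i|j+\zeta_i|$. If the $\zeta_i$ are integers, we can take $\gamma=1$ and $\rank\cE=(r-1)!$.
\end{lem}

\begin{proof}
Write $\zeta_i=a_i+\beta_i/\gamma_i$ with integers $a_i$ and $0\leq\beta_i<\gamma_i$, where $\gamma_i$ is minimal. On $\PP^1$ let $V_i=\cO(a_i-1)^{\gamma_i-\beta_i}\oplus\cO(a_i)^{\beta_i}$. Then $V_i(j)$ has Euler characteristic $\gamma_i(j+\zeta_i)$ and at most one nonzero cohomology group. Multiplication of linear forms defines a finite flat map $\nu\colon(\PP^1)^{r-1}\to\PP^{r-1}$ of degree $(r-1)!$ with $\nu^*\cO(1)=\cO(1,\ldots,1)$. By the projection and K\"unneth formulas, $\cE=\nu_*(V_1\boxtimes\cdots\boxtimes V_{r-1})$ is as required.
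\end{proof}

\subsection{Pure diagrams and the function $\lambda$}

For any integers $0=d_0<d_1<\ldots<d_r$ there is a graded module of finite length over the polynomial ring in $r$ variables whose minimal free resolution has its $i$th term generated in polynomial degree $d_i$ \cite[Theorem 0.1]{ES}. By the Herzog--K\"uhl equations, its Betti numbers satisfy
\begin{equation}\label{HK}
\frac{\beta_i}{\beta_0}=\prod_{j\neq0,i}\frac{d_j}{|d_j-d_i|}\qquad(1\leq i\leq r).
\end{equation}

\begin{lem}\label{dual}
Let $1\leq r\leq L$.
\begin{enumerate}[(i)]
\item Every real polynomial $P$ of degree $<r$ satisfies $|P(0)|\leq(\lambda(r,L)-1)\max_{w=1,\ldots,L}|P(w)|$.
\item There are integers $1=d_1<\ldots<d_r\leq L$ for which $\lambda(r,L)=\sum_{i=0}^r\beta_i/\beta_0$. Moreover, the polynomial $P$ of degree $<r$ with $P(d_i)=(-1)^{i-1}$ satisfies $|P|\leq1$ on $\{1,\ldots,L\}$ and $P(0)=\lambda(r,L)-1$.
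\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $\sum a_wt^w$ is divisible by $(1-t)^r$ if and only if $\sum a_wP(w)=0$ for all $P$ of degree $<r$. This gives (i).

Choose a minimizer $(a_w)$ with smallest support, and let $\Sigma=\{w\geq1:a_w\neq0\}$. If $|\Sigma|<r$, then $P=\prod_{w\in\Sigma}(t-w)$ violates the condition above. If $|\Sigma|>r$, the evaluations at the points of $\Sigma$ are linearly dependent. Adding multiples of such a relation changes $\sum|a_w|$ affinely, hence not at all, until some coefficient vanishes. This contradicts our choice. So $\Sigma=\{d_1<\ldots<d_r\}$ and $a_{d_i}=-l_i(0)$, where the $l_i$ are the Lagrange basis polynomials for these nodes. By \eqref{HK} we have $l_i(0)=(-1)^{i-1}\beta_i/\beta_0$, which gives the formulas for $\lambda$ and $P(0)$. Lowering $d_1,\ldots,d_r$ simultaneously does not increase \eqref{HK}, so we may assume $d_1=1$.

Finally, let $w\in\{1,\ldots,L\}\setminus\Sigma$. Replacing $a_w$ by $\epsilon$ and each $a_{d_i}$ by $a_{d_i}-\epsilon l_i(w)$ preserves the divisibility. For small $\epsilon$ it changes the sum of absolute values by $|\epsilon|+\epsilon P(w)$. Hence $|P(w)|\leq1$.
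\end{proof}

Estimates of the following kind are well known in the study of polynomials with a multiple zero at $1$; see \cite{BEK}.

\begin{lem}\label{growth}
For $1\leq r\leq L$ we have $\lambda(r,L)\geq 2L/(L-r+1)$ and $\lambda(r,L)\geq\exp\big(r^2/(2L+1)\big)$.
\end{lem}

\begin{proof}
Take $d_i$ as in Lemma \ref{dual}. Since $\sum(-1)^i\beta_i=0$ and $d_j\leq L-r+j$, we get
\[\lambda(r,L)\geq\frac{2\beta_1}{\beta_0}=2\prod_{j\geq2}\frac{d_j}{d_j-1}\geq\frac{2L}{L-r+1}.\]
The discrete Chebyshev polynomials $t_j(x)=j!\,\Delta^j\big[\binom xj\binom{x-L}j\big]$, $0\leq j<L$, have degree $j$ and are orthogonal on $\{0,\ldots,L-1\}$, with $\|t_j\|^2=\frac{(L+j)!}{(2j+1)(L-j-1)!}$ \cite[Section 2.8]{Sz}. From the definition, $|t_j(-1)|=(L+j)!/L!$. Setting $c_j=(L+j)!(L-j)!/L!^2$, we find $t_j(-1)^2/\|t_j\|^2=c_{j+1}-c_j$. So $P(w)=\sum_{j<r}t_j(-1)t_j(w-1)/\|t_j\|^2$ satisfies $P(0)=\sum_{w=1}^LP(w)^2=c_r-1$. Lemma \ref{dual}(i) yields $\lambda(r,L)\geq1+\sqrt{c_r-1}\geq\sqrt{c_r}$, and
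\[\log c_r=\sum_{i=1}^r\log\frac{L+i}{L+1-i}\geq\sum_{i=1}^r\frac{2(2i-1)}{2L+1}=\frac{2r^2}{2L+1}.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{A}}

Let $\kk$ be a field, and let $(S,\fm)$ be the localization of $\kk[x_1,\ldots,x_r]$ at the origin. The minimal Hirsch--Brown model of an almost free action, localized at the origin, is unital of rank $\dim H^*(X)$. Its homology is nonzero of finite length. So Theorem \ref{A} follows from the first assertion below.

\begin{thm}\label{alg}
Let $F$ be a $\Z/2$-graded complex of finite free $S$-modules with $0<\ell(H(F))<\infty$. If $F$ is unital, then $\rank F\geq\Theta(r)$. In general, $\rank F\geq\sqrt{\Theta(r)}$.
\end{thm}

We regard $\Z/2$-graded complexes as $2$-periodic ones and begin with some reductions. After splitting off a contractible summand, $F$ is nonzero and \emph{minimal}, meaning that $dF\subset\fm F$. An exact periodic complex of finite free modules over a regular local ring is contractible, since its cycles are arbitrarily high syzygies. Hence $F_\fp$ is contractible for all primes $\fp\neq\fm$. It follows that $\End_S(F)$ has homology of finite length. This complex is minimal and unital of rank $(\rank F)^2$, and the identity is not a boundary. So it is enough to treat unital $F$.

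We may also assume that $\kk$ is infinite of characteristic $p>0$. Indeed, choose $c$ and elements $w_i$ with $dw_i=x_i^cu$. The coordinates of $d$, $u$, $\mu$, the homotopy and the $w_i$ are quotients of polynomials whose denominators have constant term $1$. The coefficients lie in a finitely generated subring of $\kk$. Reduce modulo a maximal ideal of this subring and pass to the algebraic closure of the finite residue field. The resulting complex is minimal and unital of the same rank, and its homology is killed by the $x_i^c$.

From now on, $F\neq0$ is minimal and unital with homology of finite length, and $\kk$ is infinite of characteristic $p$. As $F$ is generically exact, its even and odd parts have the same rank $\rho$, and the endomorphism $d$ of $F=S^{2\rho}$ has rank $\rho$.

\subsection{The divisor of the unit}

Let $I_j$ be the ideal of $j\times j$ minors of $d$, with $I_0=S$. Since $F$ is minimal, and contractible away from $\fm$, the ideals $I_1,\ldots,I_\rho$ are $\fm$-primary. We call $Y\to\Spec S$ \emph{admissible} if it is the normalized blow-up of an $\fm$-primary ideal and $I_1\cO_Y,\ldots,I_\rho\cO_Y$ are invertible. Such a map is an isomorphism outside its closed fibre, which has dimension at most $r-1$. Define a Cartier divisor $D$ on $Y$, supported on the closed fibre, by
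\[\cO_Y(-D)=(I_\rho\cO_Y)(I_{\rho-1}\cO_Y)^{-1}.\]
For a coherent sheaf $Q$ supported on the closed fibre, write $h^*(Q)=\sum_i\ell(H^i(Q))$.

\begin{prop}\label{key}
Let $Y$ be admissible. Then $\cO_Y(-D)\subset\fm\cO_Y$. If $q$ is a power of $p$, if $Z\geq rqD$ is a Cartier divisor supported on the closed fibre, and if $G$ is a vector bundle on $Y$, then
\[\ell\big(H^0(G)/H^0(G(-qD))\big)\leq\rho\cdot h^*\big(G(Z)/G\big).\]
\end{prop}

\begin{proof}
Over a local ring $\cO$ of $Y$, the principal ideal $I_1\cO$ is generated by an entry $s_1$ of $d$. Row and column operations bring $d$ into the form $\operatorname{diag}(s_1,d')$, where $s_1$ divides all entries of $d'$. Then $I_{j+1}\cO=s_1I_j(d')$, so the ideals of minors of $d'$ are again principal. By induction, $d$ is equivalent to
\[\operatorname{diag}(s_1,\ldots,s_\rho,0,\ldots,0),\qquad s_1\mid s_2\mid\cdots\mid s_\rho.\]
Thus $s_\rho$ is a local equation of $D$, and it lies in $I_1\cO\subset\fm\cO$.

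Let $\cF$ be the base change of $F\otimes_S\cO_Y$ along the $q$th power map. It is unital, and its differential is locally equivalent to $\operatorname{diag}(s_1^q,\ldots,s_\rho^q,0,\ldots,0)$. As $\cF$ is generically exact, its homology sheaf $\cH$ is the torsion of the cokernel of the differential. Locally this is $\bigoplus\cO/(s_i^q)$. By Lemma \ref{unital}, both $\cH$ and the class of $u$ in $\cH$ have annihilator $\cO_Y(-qD)$.

We compute hypercohomology with the \v Cech complex of a finite affine cover, so both spectral sequences converge although $\cF$ is unbounded. Consider the map
\[H^0(G)\to\HH^0(\cF\otimes G),\qquad g\mapsto[u\otimes g].\]
If $g$ lies in its kernel, then $[u]\otimes g$ vanishes in $\cH\otimes G$, so $g\in H^0(G(-qD))$. The left hand side of the claimed inequality is therefore at most $\ell(\HH^0(\cF\otimes G))$.

Since $\cH$ is supported on the closed fibre, the spectral sequence with $E_2^{i,j}=H^i(\cH^j\otimes G)$ is concentrated in the columns $0\leq i\leq r-1$. The inclusion $G\subset G(qD)$ induces zero on $E_2$, so on hypercohomology it raises the filtration by one. The same holds for every twist of $G$. Composing $r$ such maps, we see that $\HH^0(\cF\otimes G)\to\HH^0(\cF\otimes G(Z))$ is zero. Hence $\HH^0(\cF\otimes G)$ is a quotient of $\HH^{-1}(\cF\otimes(G(Z)/G))$. Each term of the periodic complex $\cF$ is $\cO_Y^\rho$, so by the other spectral sequence this module has length at most $\rho\cdot h^*(G(Z)/G)$.
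\end{proof}

\subsection{Approximation by a system of parameters}

We want to apply Proposition \ref{key} to the pullback of a supernatural bundle. As $\cO_Y(-D)$ need not be globally generated, we first replace $D$ by a larger divisor of almost the same volume. This step is modelled on Fujita approximation and the orthogonality estimate of \cite{BDPP}. However, the only result we need is Lech's inequality \cite{Le}: the multiplicity of an $\fm$-primary ideal $\fa$ in the regular local ring $S$ satisfies $e(\fa)\leq r!\,\ell(S/\fa)$.

For $j\geq1$ let $\fa_j=H^0(Y,\cO_Y(-jD))\subset S$. This ideal does not depend on $Y$, since admissible schemes are normal and any two are dominated by a third. It contains $I_\rho^j$. By Proposition \ref{key} it is contained in the integral closure of $\fm^j$, which is $\fm^j$. Therefore
\begin{equation}\label{lech}
\eta:=\inf_{j\geq1}\frac{e(\fa_j)}{j^r}\geq1\qquad\text{and}\qquad\ell(S/\fa_j)\geq\frac{\eta\,j^r}{r!}\quad\text{for all }j\geq 1.
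\end{equation}

Fix $\epsilon>0$ and choose $a$ such that $e:=e(\fa_a)\leq(1+\epsilon)\eta a^r$. As $\kk$ is infinite, $\fa_a$ has a reduction $J=(f_1,\ldots,f_r)$. The $f_i$ form a regular sequence and $\ell(S/J)=e$. Let $W$ be the blow-up of $J$. Its exceptional divisor is $E_W=\PP^{r-1}_\kk\times_\kk\Spec S/J$, and the $f_i$ define a map $\pi\colon W\to\PP^{r-1}_\kk$ which restricts to the projection on $E_W$ and satisfies $\pi^*\cO(1)=\cO_W(-E_W)$. Let $Y$ be the normalized blow-up of $JI_1\cdots I_\rho$, with its map $\psi\colon Y\to W$, and put $E=\psi^*E_W$. Then $Y$ is admissible, and $E\geq aD$ because $J\subset\fa_a$.

Next, fix real numbers $\zeta_1,\ldots,\zeta_{r-1}\in(0,r]$ and put $P(t)=\prod(t+\zeta_i)$. For a power $q$ of $p$ let $N=\lceil q/a\rceil$, so that $NE\geq qD$. Let $\cE$ be the bundle of rank $(r-1)!$ which Lemma \ref{super} assigns to the integers $\lceil N\zeta_i\rceil$. We set
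\[G_j^W=\pi^*\cE(j),\qquad G_j=\psi^*G_j^W=G_0(-jE).\]
We now let $q\to\infty$. The constants implied by $O(\cdot)$ may depend on everything except $q$.

\begin{lem}\label{asym}
We have
\begin{align*}
\ell\big(H^0(G_0)/H^0(G_N)\big)&=eN^r\int_0^1P+O(N^{r-1}),\\
h^*(G_{-rN}/G_0)&\leq eN^r\int_{-r}^0|P|+O(N^{r-1}).
\end{align*}
\end{lem}

\begin{proof}
We first work on $W$, where $G_j^W/G_{j+1}^W=\cE(j)\otimes_\kk S/J$. The cohomology of this sheaf has total length $e\prod_i|j+\lceil N\zeta_i\rceil|$, and it is concentrated in degree $0$ if $j\geq0$. Serre vanishing and descending induction show that $H^1(G_j^W)=0$ for all $j\geq0$. Summing over $0\leq j<N$, respectively $-rN\leq j<0$, gives Riemann sums for the two integrals. This proves both claims for the $G_j^W$.

To pass to $Y$, let $\mathcal C$ be the cone of $\cO_W\to R\psi_*\cO_Y$. The projection formula gives triangles
\[R\Gamma(W,G_j^W)\to R\Gamma(Y,G_j)\to R\Gamma(W,G_j^W\otimes\mathcal C),\]
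where the first map is compatible with the inclusions for varying $j$. It suffices to show that the cohomology of the third term has total length $O(N^{r-1})$ for $|j|\leq rN$. The complex $\mathcal C$ is independent of $q$ and has finitely many nonzero cohomology sheaves. These are coherent and killed by a power of $\fm$. So they have finite filtrations whose quotients are coherent sheaves on the closed fibre $\PP^{r-1}_\kk$. Each quotient has a finite resolution by sums of line bundles. The length in question is thus bounded by a sum of terms $\dim H^*(\cE(j+c))$, where $c$ runs through a fixed finite list of integers. Each term is $O(N^{r-1})$.
\end{proof}

\begin{lem}\label{orth}
We have $\ell\big(H^0(G_0(-qD))/H^0(G_N)\big)\leq(r+1)^r\epsilon\,eN^r+O(N^{r-1})$.
\end{lem}

\begin{proof}
Put $c=rN+1$ and $s=(r-1)!$. For $1\leq i\leq r-1$, the group $H^i(\cE^\vee(c-i))$ is dual to $H^{r-1-i}(\cE(i-c-r))$, which vanishes by Lemma \ref{super}. So $\cE^\vee(c)$ is $0$-regular and hence globally generated. Since $\kk$ is infinite, $s$ general sections define a map $\cE\to\cO(c)^s$ which is an isomorphism at finitely many prescribed points. Pulling back, we obtain a map
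\[\varphi\colon G_0\to\cO_Y(-cE)^s\]
which is an isomorphism at the generic points of all components of $E$.

Let $M=c+N$. As $Y$ is normal, a section $g$ of $G_0$ lies in $G_N$ if and only if $\varphi(g)$ lies in $\cO_Y(-ME)^s$. Moreover $cE+qD\geq a(M-1)D$, so $\varphi$ maps $H^0(G_0(-qD))$ into $\fa_{a(M-1)}^{\oplus s}$. The module in the lemma therefore embeds into
\[\big(\fa_{a(M-1)}/H^0(\cO_Y(-ME))\big)^{\oplus s}.\]
The ideal $H^0(\cO_Y(-ME))$ contains $J^M$, which has colength $e\binom{M+r-1}r$. By \eqref{lech}, the length is at most
\[s\Big(e\binom{M+r-1}{r}-\frac{\eta a^r(M-1)^r}{r!}\Big)=\frac{(e-\eta a^r)M^r}{r}+O(N^{r-1}).\]
It remains to note that $e-\eta a^r\leq\epsilon e$ and $M=(r+1)N+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Apply Proposition \ref{key} to $G=G_0$ and $Z=rNE$. With Lemmas \ref{asym} and \ref{orth} we obtain
\[eN^r\Big(\int_0^1P-(r+1)^r\epsilon\Big)\leq\rho\,eN^r\int_{-r}^0|P|+O(N^{r-1}).\]
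Divide by $eN^r$, let $q\to\infty$, and then let $\epsilon\to0$. The result is
\begin{equation}\label{int}
\int_0^1P\leq\rho\int_{-r}^0|P|.
\end{equation}
The derivative of $t\mapsto C_r(1+2t/r)$ has positive leading coefficient and $r-1$ roots in $(-r,0)$, so \eqref{int} applies to it. The left hand side becomes $C_r(1+2/r)-1$. The integral on the right is the total variation of $C_r$ on $[-1,1]$, which is $2r$. Hence $\rank F=2\rho\geq\Theta(r)$.
\end{proof}

The table compares Theorem \ref{A} with the bound from \cite{Am}. The first three values of $\Theta$ are rounded up to the next integer.
\begin{center}
\begin{tabular}{c|ccccc}
$r$&11&16&25&50&100\\ \hline
$2(r+\lfloor r/3\rfloor)$&28&42&66&132&266\\ \hline
$\Theta(r)$&32&86&413&$>13\,000$&$>2\,000\,000$
\end{tabular}
\end{center}

\begin{rem}
No other choice of $P$ in \eqref{int} leads to an exponential bound. The polynomial $\int_0^tP$ has degree $r$ and is bounded on $[-r,0]$ by $\int_{-r}^0|P|$. By the extremal property of $C_r$, the quotient of the two integrals is at most $C_r(1+2/r)\leq e^{2\sqrt r}$.
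\end{rem}

Theorem \ref{alg} also gives a bound for elementary abelian $p$-groups which is uniform in $p$. It complements the bound $p^{r/(p-1)}$ for free simplicial actions announced in \cite{Va}, which is stronger for fixed $p$ and large $r$ but tends to $1$ as $p\to\infty$.

\begin{cor}
Let $\kk$ have characteristic $p$, and let $C$ be a bounded complex of finite free $\kk[(\Z/p)^r]$-modules with $H(C)\neq0$. Then $\dim H(C)\geq\frac12\sqrt{\Theta(r)}$.
\end{cor}

\begin{proof}
Let $g_1,\ldots,g_r$ generate the group and put $\theta=\sum x_i(g_i-1)$, so that $\theta^p=0$. Let $F$ be the $2$-periodic total complex of
\[\cdots\to S\otimes C\xrightarrow{\ \theta\ }S\otimes C\xrightarrow{\theta^{p-1}}S\otimes C\xrightarrow{\ \theta\ }\cdots.\]
Over the residue field $\kappa$ of a prime $\fp\neq\fm$, the group algebra is free over $\kappa[\theta]/(\theta^p)$. So $F\otimes\kappa$ is exact and $F_\fp$ is contractible. The minimal summand of $F$ has rank $\dim H(F/\fm F)=2\dim H(C)>0$. It is not contractible, hence not exact, and Theorem \ref{alg} applies.
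\end{proof}

\section{Proof of Theorem \ref{B}}

In the presence of a bound on the degrees, we can work directly on projective space. The following refines the use of \cite[Proposition 4.1]{Zo}, where only the first two Betti numbers of a pure diagram are taken into account.

\begin{prop}\label{graded}
Let $K$ be a model of rank $r\geq1$ with formal dimension $n$ and Betti numbers $b_j$. Assume that $\delta$ vanishes on $H^{\leq m}(K)$ and that $\beta:=b_m+b_{m-2}+b_{m-4}+\ldots$ is positive. Then $n\geq r+m$ and
\[\sum_{j>m}b_j\geq(\lambda(r,L)-1)\,\beta,\qquad L=\Big\lfloor\frac{n+r-m}2\Big\rfloor.\]
\end{prop}

\begin{proof}
The degree $m$ part of $R\otimes H^*(K)$ is nonzero, and $\delta$ vanishes in degrees $\leq m$. So $H^m(B)\neq0$. Lemma \ref{fd} gives $n\geq r+m$, and thus $L\geq r$.

Take $P$ as in Lemma \ref{dual}(ii). It has one root in each interval $(d_i,d_{i+1})$. Choose rational numbers $\zeta_i\in(d_i,d_{i+1})$, put $\tilde P(t)=\prod(\zeta_i-t)$, and let $\cE$ and $\gamma$ be as in Lemma \ref{super} for $\kk=\Q$. The Hirsch--Brown model defines a complex $\cF$ on $\PP^{r-1}$ with terms
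\[\cF^l=\bigoplus_{j\equiv l\ (2)}\cO\Big(\frac{l-j}2\Big)\otimes H^j(K),\qquad l\in\Z.\]
It is exact because $H^*(B)$ is finite dimensional. The summands with $j\leq m$ form a subcomplex $\cF'$ with zero differential. If $\cF''$ denotes the quotient, then
\[\HH^m(\cF'\otimes\cE)\cong\HH^{m-1}(\cF''\otimes\cE).\]
The left hand side contains $H^0(\cF'^{\,m}\otimes\cE)$. Since $\tilde P(t)\geq\tilde P(0)$ for $t\leq0$, it has dimension at least $\gamma\tilde P(0)\beta$. The dimension of the right hand side is at most
\[\sum_{j>m}b_j\sum_{(i,w)}\dim H^i(\cE(-w)),\]
where the inner sum runs over the pairs of integers with $0\leq i\leq r-1$ and $2w=i+j+1-m$. All these pairs satisfy $1\leq w\leq L$.

A pair contributes only if $i=\#\{l:\zeta_l<w\}$. The $\zeta_l$ are separated by integers, so this number grows by at most $1$ when $w$ grows by $1$. On the other hand, $i-2w$ is determined by $j$. Hence at most one pair contributes for each $j$, and
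\[\tilde P(0)\,\beta\leq\max_{w=1,\ldots,L}|\tilde P(w)|\sum_{j>m}b_j.\]
The claim follows by letting the $\zeta_i$ tend to the roots of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For (i), decompose the model of the action as in \eqref{split}. The reduced model $K'$ has rank $r-z$, formal dimension $n-z$ and first Betti number $b-z$. Its Hirsch--Brown differential vanishes on $H^{\leq1}(K')$. Proposition \ref{graded} with $m=1$ yields
\begin{equation}\label{reduced}
\dim H^*(X)=2^z\dim H^*(K')\geq2^z\big(1+(b-z)\,\lambda(r-z,L-z)\big).
\end{equation}
If $z=b$ or $z=r$, the proposition does not apply, but \eqref{reduced} is trivial since $\lambda(0,\cdot)=1$.

In (ii), the degree $k$ exists because $\chi(X)=0$. The space $H^{<k}(X)$ is concentrated in even degrees, so $\delta$ vanishes on it. The inequalities follow from Proposition \ref{graded} with $m=k-1$ and from Lemma \ref{growth}. Optimality is shown by the next example.
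\end{proof}

\begin{ex}
Let $k\geq3$ be odd, let $c=n-r\geq k-1$, and put $L=\lfloor(n+r-k+1)/2\rfloor$. Take an $R$-module $M$ of finite length with a pure resolution of the type given by Lemma \ref{dual}(ii), and place its generators in degree $k-1$. Its top degree is $k-1+2(d_r-r)\leq c$. In particular, it is a module over $R/R^{>c}$. For $s\geq1$ consider the square-zero extension
\[B=R/R^{>c}\oplus M^{\oplus s}\oplus V\]
with zero differential, where $V$ is a copy of $\Q$ in degree $c$ if $c$ is odd, and $V=0$ otherwise. This cdga is a model of a simply connected finite complex, and so of a compact manifold with boundary. Let $X$ be a smooth principal $T^r$-bundle over it whose Chern classes are nonzero multiples of the $x_i$. Then $\fd(X)=n$ and $H^*(X)=\Tor^R(B,\Q)$.

The group $\Tor_i^R(M,\Q)$ has dimension $\beta_i$ and sits in degree $k-1+2d_i-i\geq k-1+i$, with equality for $i=0,1$. Apart from the unit, the other summands of $B$ contribute only in degrees $\geq k$. Hence $k$ is the least odd degree in which $X$ has cohomology, and $\dim H^{<k}(X)=1+s\beta_0$. As $s\to\infty$, the ratio $\dim H^*(X)/\dim H^{<k}(X)$ tends to $\sum\beta_i/\beta_0=\lambda(r,L)$.
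\end{ex}

Let us compare Theorem \ref{B} with \eqref{zoller}. Multiplication by $(1-t)^z$ shows that $2^z\lambda(r-z,L-z)\geq\lambda(r,L)$. For $L\leq(n+r-1)/2$, Lemma \ref{growth} gives $\lambda(r,L)\geq2\frac{n+r-1}{n-r+1}$. So part (i) implies the first bound in \eqref{zoller} for $n>r$, and part (ii) implies the second one unless $k=1$ and $n-r$ is even. In that case we get the fraction $\frac{n+r}{n-r+2}$ instead, and $X=T^2$ shows that a correction is needed. The gain is considerable: for $n=2r$, the constant $2\frac{n+r-1}{n-r+1}$ is less than $6$, while ours is at least $e^{r^2/(3r+1)}$.

\section{Lower bounds for c-symplectic spaces}

Let $X$ be a c-symplectic finite CW-complex of formal dimension $n$ with an almost free $T^r$-action. By a theorem of Lupton and Oprea \cite{LO}, see also \cite[Theorem 1.5]{Zo}, its first Betti number satisfies $b\geq r$. Decompose the model of the action as in \eqref{split} and write $s=r-z$.

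\begin{lem}\label{half}
We have $s\leq n/2$.
\end{lem}

\begin{proof}
Represent the symplectic class by a cocycle
\[\omega=\omega_0+\sum_ia_iy_i+\sum_{i<j}c_{ij}y_iy_j,\]
with $\omega_0\in B^2$, $a_i\in B^1$ and a skew-symmetric rational matrix $(c_{ij})$. The coefficient of $y_j$ in $d\omega=0$ gives $\sum_ic_{ij}[\xi_i]=0$, so $c_{ij}=0$ whenever $i>z$. Thus each term of $\omega$ involves at most one of $y_{z+1},\ldots,y_r$. If $s>n/2$, then $\omega^{n/2}$ lies in $B\otimes\Lambda^{<r}(y_1,\ldots,y_r)$. It is then exact by Lemma \ref{fd}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $s=0$, the claim follows from \eqref{split}. Otherwise $H^2(B)\neq0$, so $n>r$, and $1\leq s\leq9$ by Lemma \ref{half}. We have $b-z\geq s$, and $\lambda$ is non-increasing in its second argument. So \eqref{reduced} gives
\[\dim H^*(X)\geq2^z\big(1+s\,\lambda(s,L_s)\big),\qquad L_s=\lfloor(17+s)/2\rfloor.\]
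We have to check that $1+s\,\lambda(s,L_s)\geq2^s$. For $s\leq2$ this follows from $\lambda\geq2$. For the other values we use Lemma \ref{dual}(i) in the variable $x=L_s+1-2w$. If $Q$ is an even or odd polynomial of degree $<s$, it says that $\lambda(s,L_s)\geq1+\sigma$, where $\sigma$ is the quotient of $|Q(L_s+1)|$ by the maximum of $|Q|$ on the nonnegative integers among $L_s-1,L_s-3,\ldots$. The following polynomials suffice.
\begin{center}
\begin{tabular}{c|c|l|c|c|c}
$s$&$L_s$&$Q$&$\sigma\geq$&$1+s(1+\sigma)\geq$&$2^s$\\ \hline
3&10&$x^2-41$&2&10&8\\
4&10&$x(x^2-61)$&3.6&19&16\\
5&11&$x^4-100x^2+1152$&6.5&38&32\\
6&11&$x(x^2-36)(x^2-92)$&10.7&71&64\\
7&12&$(x^2-9)(x^2-57)(x^2-113)$&17.5&130&128\\
8&12&$x(x^2-25)(x^2-65)(x^2-117)$&34.8&287&256\\
9&13&$(x^2-4)(x^2-40)(x^2-88)(x^2-141)$&62.7&574&512
\end{tabular}
\end{center}
Hence $\dim H^*(X)\geq2^{z+s}=2^r$ in all cases.
\end{proof}

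\end{document}
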